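\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\def\bP{{\mathbb P}}\def\bC{{\mathbb C}}\def\bQ{{\mathbb Q}}
\def\cO{{\mathcal O}}\def\cE{{\mathcal E}}\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}\def\cW{{\mathcal W}}\def\cC{{\mathcal C}}
\def\Supp{\operatorname{Supp}}\def\vol{\operatorname{vol}}

\begin{document}
\title{Slope positivity and rational curves in open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Campana characterised slope rationally connected orbifold pairs by the positivity of their tangent bundle on a movable class. We show that positivity along a complete curve is always realised by a rational curve, in the same numerical ray and inside any Zariski open set containing the curve. In particular, a smooth complex quasi-projective variety which contains a complete curve with ample restricted tangent bundle contains a very free complete rational curve. Nothing is assumed about the boundary, so the result applies to the smooth locus of a normal variety with arbitrary singularities.
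\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,D)$ be a smooth complex projective orbifold pair, and $T(X,D)$ its orbifold tangent bundle, defined on a Kawamata cover. Campana's main theorem \cite[Theorem 1.1]{Ca} shows that three properties are equivalent: no fibration has a pseudo-effective orbifold base of positive dimension; high orbifold cotangent tensors, twisted by a fixed ample bundle, have no sections; and $\mu_{\alpha,min}(T(X,D))>0$ for some class $\alpha$ interior to the movable cone. Such pairs are called \emph{slope rationally connected}.

That theorem produces no rational curves, and it concerns the whole of $X$. We prove a version which produces rational curves and is local for the Zariski topology: they avoid any closed set avoided by a curve witnessing the positivity. If this set contains a divisor, the relevant classes lie on the boundary of the movable cone and cannot be moved to its interior.

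A \emph{curve} in a variety means a non-constant morphism from a smooth connected \emph{projective} curve. Our first main result is:

\begin{theorem}\label{main}
Let $U$ be a smooth complex quasi-projective variety, and $f:C\to U$ a curve with $f^*T_U$ ample. Then $U$ contains a very free rational curve $g:\bP^1\to U$.

More precisely, let $X$ be a smooth projective compactification of $U$, and $\cE$ a vector bundle on $U$ with $f^*\cE$ ample. One can choose $g$ so that its class in $N_1(X)$ is a positive multiple of the class of $f$, and $g^*\cE$ is ample.
\end{theorem}

The hypothesis is clearly necessary. It cannot be weakened to `nef of positive degree': the total space of an ample line bundle on an elliptic curve contains no complete rational curve. For orbifold pairs we obtain:

\begin{theorem}\label{orb}
Let $(X,D)$ be a smooth projective orbifold pair, with arbitrary rational coefficients in $[0,1]$, and $U\subset X$ any Zariski open set. Let $f:C\to U$ be a curve, not contained in $\Supp D$, along which $T(X,D)$ is ample. Then there is a rational curve $g:\bP^1\to U$ with the same properties, whose class is a positive multiple of that of $f$.

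If the components $D_i$ meeting $U$ have finite integral multiplicities $m_i$, one can also require all contact orders of $g$ with $D_i$ to equal $m_i$.
\end{theorem}

The case $U=X$ adds to Campana's theorem the following properties. The last one is his conjecture \cite[\S11]{Ca} for finite integral multiplicities.

\begin{corollary}\label{src}
$(X,D)$ is slope rationally connected if and only if $T(X,D)$ is ample along some rational curve not contained in $\Supp D$. For finite integral multiplicities, this holds if and only if two general points are joined by a rational curve whose contact orders with each $D_i$ equal $m_i$.
\end{corollary}

Other open sets give results on singular varieties.

\begin{corollary}\label{sing}
Let $Y$ be a normal projective variety of dimension $n$.
\begin{enumerate}
\item If $\mu_{H^{n-1},min}(T_Y)>0$ for some ample $H$, then $Y_{reg}$ contains very free rational curves.
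\item If $(Y,\Delta)$ is a $\bQ$-factorial log canonical Fano pair, then $Y_{reg}$ contains very free rational curves if and only if $H^0(Y_{reg},\Omega^{\otimes m})=0$ for all $m>0$.
\end{enumerate}
\end{corollary}

Let us compare with earlier work. Under the hypothesis of Theorem \ref{main}, $X$ is known to be rationally connected \cite{BM,CP}, but the curves so obtained may leave $U$. Jovinelly, Lehmann and Riedl \cite{JLR} found very free curves in $U$ of \emph{higher genus}. Chen and Tseng \cite{CT1,CT2} found \emph{affine} lines in $U$, assuming only $\deg f^*T_U>0$. Complete rational curves in the smooth locus were constructed by Keel and McKernan \cite{KM} for log del Pezzo surfaces, and by Xu \cite{Xu} for all klt Fano varieties. Chen and Tseng \cite{CT2} treated klt weak log Fano orbifolds; see also \cite{LT}. For singular varieties, \cite{Xu,CT2} use the minimal model program to cancel intersections with exceptional divisors against rational curves lying in them. We keep this idea of cancellation. In our setting the boundary need not be contractible, and we use neither the minimal model program nor these results.

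Here is a brief description of the proof. Degenerating a covering family of curves gives, on a suitable blow-up, a logarithmic curve whose rational components are free. These components can be reassembled into new trees and smoothed (\S\ref{slog}). In \S\ref{sclass} we show that \emph{one} very free rational curve in $U$ suffices to approximate all classes of positive slope. To find one, we degenerate curves of large genus with general moduli. If the component of positive genus does not fall into a divisor, a rational curve is read off from the limit. If it does, we replace it by a rational curve, by induction on the dimension (\S\ref{stypes} and \S\ref{sproof}).

\smallskip
\noindent{\bf Conventions.} We use freely the deformation theory of free rational curves \cite[II.3, II.7]{Ko1}. A rational curve through a very general point is free. A general deformation of a free curve avoids a given set of codimension two, and meets a given divisor transversally at general points. Trees of free curves can be smoothed.

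For $U\subset X$ open, $\cR(U)\subset N_1(X)$ is the convex cone generated by the free rational curves of $U$. If $\tau$ is very free in $U$, every rational class in $\cR(U)+\bQ_{>0}\tau$ has a multiple represented by a very free curve of $U$. In that case $\pi_1(U)$ is finite, since the deformations of $\tau$ fixing a point dominate $U$ and their total space maps trivially to $\pi_1(U)$.

\section{Logarithmic trees}\label{slog}

\subsection{Definitions}
Let $X$ be smooth projective, $B=\sum_{i\in I}B_i$ a simple normal crossing divisor, $s_i$ the canonical section of $\cO(B_i)$, and $T^{log}=T_X(-\log B)$. The following description of logarithmic maps is essentially that of \cite{FT}.

\begin{definition}
A \emph{log curve} is a morphism $f$ to $X$ from a connected nodal projective curve with marked smooth points, called \emph{legs}. Each component $a$ carries a \emph{position} $\varphi(a)\in\bQ_{\ge0}^I$ and non-zero rational sections $\zeta_{a,i}$ of $f^*\cO(B_i)|_a$. The \emph{contact} of $a$ at a point is the vector of orders of the $\zeta_{a,i}$. We require:
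\begin{enumerate}
\item $\varphi_i(a)>0$ if $f(a)\subset B_i$; otherwise $\varphi_i(a)=0$ and $\zeta_{a,i}=f^*s_i$.
\item Contacts vanish outside nodes and legs, and are non-negative at legs.
\item At a node joining $a$ to $b$ the contacts are opposite vectors $m$ and $-m$, and $\varphi(b)-\varphi(a)=\ell m$ for a rational \emph{length} $\ell>0$. For suitable local coordinates $u,v$, the sections $u^{-m_i}\zeta_{a,i}$ and $v^{m_i}\zeta_{b,i}$ agree at the node for every $i$.
\end{enumerate}
\end{definition}

Scale positions and lengths to be integers. The formulas $s_i=t^{\varphi_i(a)}\zeta_{a,i}$ and $uv=t^\ell$ then define a logarithmic map over the standard log point.

On a component $a$, the bundle $f^*T^{log}$ receives the logarithmic derivative $d_a$ of $(f,\zeta_a)$. It also has the global section $n_a=\sum\varphi_i(a)x_i\partial_{x_i}$, where $x_i$ is a local equation of $B_i$. A rational component is \emph{free} if every line bundle quotient of $f^*T^{log}|_a$ killing $d_a$ has non-negative degree. A \emph{log tree} is a log curve of genus zero with free components.

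A quotient which does not kill $n_a$ has a section, hence non-negative degree. We get two facts.

(F1) Freeness is preserved by rational covers, and by multiplying the $\zeta_{a,i}$ by $h^{\varphi_i(a)}$ for a rational function $h$. Indeed the latter changes $d_a$ by a multiple of $n_a$.

(F2) Let $a$ lie in exactly one component $E$ of $B$, and put $B_E=(B-E)|_E$. If $a$ is a general member of a family covering $E$ with fixed contacts along $B_E$, it is free. This follows from generic smoothness, as $T^{log}|_E/n_a=T_E(-\log B_E)$. The same holds for position $0$ and families covering $X$.

\subsection{Smoothing and attaching}

\begin{lemma}\label{smooth}
A non-constant log tree deforms to a rational curve of the same class which meets $B$ only at the legs, with the same contacts. The deformations of this curve with fixed contacts cover $X$. A leg having contact with $B_i$ only sweeps out $B_i$.
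\end{lemma}

\begin{proof}
Let $N$ be the cokernel of the logarithmic differential, and $p$ a smooth point. On each component $N$ is the sum of a torsion sheaf and a nef bundle. Ordering the components from the one containing $p$, we filter $N(-p)$ by quotients of the sheaves $N|_a(-1)$. So $H^1(N(-p))=H^1(N)=0$. The obstructions to deforming the log map and its source over $\bC[t]/t^k$ lie in $H^1(N)$ (\cite[\S3]{Ka}; compare \cite[\S7]{NS}). The formal deformation is algebraic, with smooth generic fibre. There $N$ is globally generated, by semicontinuity, which gives the last two claims.
\end{proof}

A \emph{branch} is a tree of free rational components cut off by a node.

\begin{lemma}\label{attach}
Let $a,a'$ be components lying in $B_i$ and in no other component of $B$. Suppose a branch is attached to $a'$ at a point $p'$ lying on at most one other $B_j$. It can then be attached to $a$ at any point having the same image and contact as $p'$.
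\end{lemma}

\begin{proof}
Rescale the positions and lengths in the branch so that $\varphi(a)=\varphi(a')$. It remains to match the leading coefficients along $B_i$ and $B_j$. Changing $u$ multiplies them by $(c^{m_i},c^{m_j})$, where $m_j>0$ if $B_j$ occurs. Replacing each $\zeta_b$ in the branch by $c^{\varphi(b)}\zeta_b$ multiplies them by $(c^{\varphi_i(a)},1)$. Together these operations are transitive.
\end{proof}

In the same way, a free curve of position $0$ with a leg of contact $k$ along $B_i$ can be attached by this leg at a point of $a$ with the same image and contact $-k$.

\subsection{Degenerations}

\begin{lemma}\label{degen}
Let $\cC\to M$ be a family of curves covering $X$, and $v$ a divisorial valuation of $\bC(M)$. There is a smooth birational model $X'$, with a simple normal crossing divisor $B'$, on which the limits along $v$ form a family of log curves as follows.
\begin{enumerate}
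\item Each component lies in at most one $B'_i$. It sweeps out this $B'_i$, or $X'$ if there is none.
\item Each node or leg lies on at most two $B'_i$, and sweeps out a component of their intersection.
\item The rational components are free.
\item The legs are the limits of the points where a general curve of $M$ meets $B'$, with the same contacts.
\end{enumerate}
We may assume that $X'$ dominates a given model, and that $B'$ contains the exceptional divisors and the preimage of a given divisor of $X$.
\end{lemma}

\begin{proof}
Compactify so that $v$ is a divisor $\Gamma$ of $M$. By \cite[Theorem 1.1]{ADK} and \cite[Proposition 4.4]{AK}, the evaluation has a birational model $\cC'\to X'$ which is toroidal and equidimensional, with $X'$ smooth and the preimage of $\Gamma$ in the boundary. A stratum of codimension $c$ then dominates a stratum of codimension at most $c$.

Localise at the generic point of $\Gamma$, make a ramified base change killing the multiplicities, and normalise. We get a log smooth family of curves with reduced nodal special fibre $\{t=0\}$, whose horizontal boundary consists of sections. Let $\varphi_i(a)$ be the order of $s_i$ along $a$, and $\zeta_{a,i}=(s_i/t^{\varphi_i(a)})|_a$. Each $s_i$ is locally a unit times a monomial, so this is a log curve satisfying (1), (2) and (4).

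The logarithmic differential of the evaluation is generically surjective along $a$, by (1). The logarithmic tangent bundle of the total space, modulo that of the fibres, is trivial on $a$. This gives (3).
\end{proof}

\subsection{Trees built from a path}
The next construction amounts to replacing the parameter $t$ by a monomial function on the curve. Let $a_0,\dots,a_l$, with $l\ge1$, be a path in a log curve with integral positions and lengths. Let $\ell_j$ and $m_j$ be the length and the contact of $a_{j-1}$ at its node with $a_j$. Put $w_j=\ell_{j+1}+\dots+\ell_l$. Assume that $a_1,\dots,a_{l-1}$ are free rational curves whose other nodes cut off branches, called \emph{side branches}.

\begin{lemma}\label{path}
{\rm(a)} There is a branch made of covers of $a_1,\dots,a_{l-1}$ and copies of their side branches. It attaches, at the image of the first node, to a component of position $\varphi(a_0)/w_0$ and contact $w_0m_1+\varphi(a_0)$. Its legs are copies of old legs, and one new leg of contact $\varphi(a_l)$. For $l=1$ it reduces to this leg.

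{\rm(b)} Suppose $a_0$ is also free and rational, with side branches at its other nodes. Adding a cover of $a_0$ and copies of these branches gives a log tree, except that the contact at one general point of this cover is $-\varphi(a_0)$.
\end{lemma}

\begin{proof}
Choose a coordinate $y_j$ on $a_j$ vanishing at the node with $a_{j+1}$, with its pole at the node with $a_{j-1}$, or at a general point if $j=0$. Scale these successively so that $u=y_j$ and $v=1/y_{j+1}$ match the leading coefficients. For $j<l$ let $a_j'$ be the cover $y_j=z_j^{w_j}$, and put
$$\varphi(a'_j)=\varphi(a_j)/w_j,\qquad \zeta_{a'_j}=z_j^{\varphi(a_j)}\zeta_{a_j}.$$
It is free by (F1). Its contact at $z_j=0$ is
$$w_jm_{j+1}+\varphi(a_j)=w_{j+1}m_{j+1}+\varphi(a_{j+1}).$$
For $j<l-1$ this is opposite to the contact of $a'_{j+1}$ at infinity. The leading coefficients still match, and the length is $\ell_{j+1}/(w_jw_{j+1})$. For $j=l-1$ the contact is $\varphi(a_l)$, as $w_l=0$. At each preimage $z_j=c$ of a side node attach a copy of the side branch, with positions and lengths divided by $w_j$ and each $\zeta_b$ multiplied by $c^{\varphi(b)}$.
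\end{proof}

\section{Families of free curves}

\subsection{Increasing positivity}
The following use of Frobenius goes back to Mori; for $r=0$ see \cite[\S3]{JLR}.

\begin{lemma}\label{frob}
Let $f:C\to U$ meet a smooth divisor $E$ transversally at $p_1,\dots,p_r$, where $r\ge0$. Let $T'\subset f^*T_U$ be the subsheaf of fields tangent to $E$ at these points, and assume it is ample. For arbitrarily large $q$ there is a curve in $U$ of the same genus and $q$ times the class, with contact $q$ along $E$ at $r$ marked points. Its deformations with these contacts are governed by a bundle of arbitrarily large minimal slope.
\end{lemma}

\begin{proof}
Spread out, reduce modulo a large prime, and compose with an iterate $F$ of Frobenius of degree $q$. The deformations with contact at least $q$ at the marked points are governed by $F^*T'$, whose minimal slope tends to infinity with $q$. So they are unobstructed and lift to characteristic zero. Conclude by semicontinuity.
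\end{proof}

Take $r=0$. The deformations of the new curve, with two marked points, dominate $M_{g,2}\times U\times U$, and the general one avoids any set of codimension two. So the class $\alpha$ of $f$ is movable on any smooth compactification $X$, and $\mu_{\alpha,min}(T_X)>0$. Conversely:

\begin{lemma}\label{curves}
Let $\cE$ be a vector bundle on a projective manifold $X$, and $\alpha$ a movable class with $\mu:=\mu_{\alpha,min}(\cE)>0$. Then $\alpha$ is a limit of multiples of classes of covering curves on which $\cE$ is ample.
\end{lemma}

\begin{proof}
Let $P$ be the bundle of lines in $\cE^{\oplus k}$, with $k>\operatorname{rk}\cE$, and $\xi=\cO_P(1)$. Define $\tilde\alpha\in N_1(P)$ to lift $\alpha$, with $\xi\cdot\tilde\alpha=-\mu$. If $j\xi+L$ is effective, with $L$ pulled back from $X$, then $L\cdot\alpha\ge j\mu$ by the tensor product theorem \cite{GKP}. So $\tilde\alpha$ is movable \cite{BDPP}. The rays of irreducible covering curves are dense in the movable cone \cite[\S3]{LX}. On such a curve, close to $\tilde\alpha$ and through a general point, $\cE$ is generically generated by copies of the ample bundle $-\xi$. So it is ample.
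\end{proof}

\subsection{Connected fibres}
The next lemma is a variant of results of Koll\'ar \cite{Ko2}.

\begin{lemma}\label{conn}
Let $U$ be smooth and simply connected, and $x\in U$ general. Let $M$ be a component of the space of very free curves whose members meet every prime divisor of $U$. Smoothing trees of $m$ members of $M$, for suitable arbitrarily large $m$, gives an irreducible family $N$ of very free curves with $f(0)=x$ such that $f\mapsto f(\infty)$ has connected general fibres.
\end{lemma}

\begin{proof}
For a family $N$ obtained in this way, let $\pi:U_N\to U$ be the normalisation of $U$ in the algebraic closure of $\bC(U)$ in $\bC(N)$. Choose $N$ with $\deg\pi$ minimal. The evaluation of $N\times(\bP^1\setminus0)$ lifts to $U_N$.

Take $f\in N$ and $y\in\bP^1$ general. Attach at $y$ a constant component, carrying one tooth from each component of the space of members of $M$ through $f(y)$. For fixed $(f,y)$ these configurations form an irreducible family. They are unobstructed with $0\mapsto x$, and smooth to a family $N'$. By normality, the lifting to $U_{N'}$ extends to the nodal curves minus $0$. Restricted to $f$, it embeds $\bC(U_{N'})$ in $\bC(U_N)$. So $U_{N'}=U_N$, by minimality.

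The pairs $(f,y)$ dominate $U_N$. Hence a general member of $M$ lifts to $U_N$ through every sheet. The evaluation of the total family is smooth along the teeth, so $\pi$ is unramified along these lifts. Thus $\pi$ is unramified in codimension one, hence an isomorphism. Passing repeatedly from $N$ to $N'$ makes $m$ large.
\end{proof}

For a rational curve $\rho$, let $s(\rho)$ be the least degree of a summand of $\rho^*T_X$. We need a Grauert--M\"ulich estimate, as in \cite{LR}.

\begin{lemma}\label{gm}
Let $\beta$ be the class of a very free curve meeting every prime divisor of a projective $n$-fold $X$. For suitable arbitrarily large $m$ there is a very free curve $\rho$ of class $m\beta$ with $s(\rho)\ge m\mu_{\beta,min}(T_X)-n$.
\end{lemma}

\begin{proof}
$X$ is simply connected. Let $M'$ be the component of $\operatorname{Hom}(\bP^1,X)$ containing the family $N$ of Lemma \ref{conn}. Then $M'\times\bP^1\to X$ has connected general fibres, and its relative tangent bundle has degrees at least $-1$ on the curves. So each gap of size at least $2$ in the generic splitting type comes from a subsheaf of $T_X$ \cite[II.2.1]{OSS}. The quotient below the last such gap, or all of $T_X$ if there is none, has slope at least $m\mu_{\beta,min}(T_X)$. Its summands differ by less than $n$.
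\end{proof}

\subsection{Curves meeting the boundary once}
The substitution $z^{-k}$ below is a standard device for analytic discs (compare \cite{Po}). Analytic gluing of rational curves is used for Runge type theorems in \cite{Go,DGX,Wu}.

\begin{lemma}\label{once}
Let $U$ be as in Lemma \ref{conn}, and $X$ a smooth projective compactification whose boundary is a divisor with components $Z_i$. For each $i$ there is a free rational curve $\theta_i$ in $X$ with $Z_j\cdot\theta_i=\delta_{ij}$.
\end{lemma}

\begin{proof}
Take $x$ very general, and a chart $a(w)$ centred at $x$. Take coordinates at a general point of $Z_i$, the first of which defines $Z_i$, and put $b(z,w)=(ze^{w_1},w_2,\dots,w_n)$. After scaling, the circle $b(S^1,0)$ lies in the open set over which $N\to U$ is a fibration with connected fibres. So it lifts to $N$.

Two-point evaluation of very free curves is a submersion. Extend the lift to small real $w$, approximate it by a real analytic one, and complexify. We obtain very free curves $F_{z,w}:\bP^1\to U$ with
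$$F_{z,w}(0)=a(w),\qquad F_{z,w}(\infty)=b(z,w),$$
holomorphic for $w$ in a small ball and $z$ near the closure of an annulus $A=\{1-2\eta<|z|<1+2\eta\}$.

Put $G_k(z,w)=F_{z,w}(z^{-k})$, $\Delta_0=\{|z|<1-\eta\}$ and $\Delta_\infty=\{|z|>1+\eta\}\cup\{\infty\}$. For large $k$, and $w$ in a smaller ball,
$$G_k=b(z,w+\epsilon_0(z,w))\ \text{ on }A\cap\Delta_0,\qquad G_k=a(w+\epsilon_\infty(z,w))\ \text{ on }A\cap\Delta_\infty.$$
Here $\epsilon_0,\epsilon_\infty$ and their $w$-derivatives tend uniformly to $0$. We seek small bounded holomorphic maps $h_0,h,h_\infty$ on $\Delta_0,A,\Delta_\infty$ with $h_\infty(\infty)=0$ and
$$h_0-h=\epsilon_0(z,h),\qquad h_\infty-h=\epsilon_\infty(z,h)$$
on the overlaps. Splitting Laurent series gives a bounded right inverse of the linear left-hand side. The contraction principle then gives a solution.

The maps $b(z,h_0)$, $G_k(z,h)$ and $a(h_\infty)$ glue to a rational curve. It meets the boundary only at $z=0$, transversally on $Z_i$. It passes through $x$, so it is free.
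\end{proof}

\section{Classes of free rational curves}\label{sclass}

\subsection{The projective case}

\begin{proposition}\label{proj}
Let $X$ be a rationally connected projective manifold. Every movable class $\alpha$ with $\mu_{\alpha,min}(T_X)>0$ lies in $\overline{\cR(X)}$.
\end{proposition}

\begin{proof}
Suppose not. Fix a rational class $\tau$ in the relative interior of $\cR(X)$. The segment $[\tau,\alpha]$ leaves $\overline{\cR(X)}$ at a point $\alpha_0$. There is a real divisor $L$, non-negative on $\cR(X)$, with $L\cdot\alpha_0=0$ and $L\cdot\alpha<0$.

\emph{Step 1.} Every prime divisor meets some free curve. So rational classes in the relative interior of $\cR(X)$ have multiples to which Lemma \ref{gm} applies. The function $\mu_{\bullet,min}(T_X)$ is concave, and positive at $\tau$ and $\alpha$. It is therefore bounded below by a positive constant on a sequence of such classes tending to $\alpha_0$. Thus, for every $\varepsilon>0$, there are very free curves $\rho$ with
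\begin{equation}\label{cheap}
L\cdot\rho\le\varepsilon s(\rho),\qquad s(\rho)\text{ arbitrarily large}.
\end{equation}

\emph{Step 2.} By Lemmas \ref{curves} and \ref{frob}, there is a family of curves $C$ with $L\cdot C<0$, dominating $M_g$ for some $g\ge2$, whose general member avoids any set of codimension two. Apply Lemma \ref{degen} to a valuation centred over a stable curve with only rational components. On $X'$, the class of $C$ becomes a sum of rational curves, each free in $X'$ or in a component of $B'$.

Choose $c_1,c_2,\dots\ge0$, successively maximal, such that $L'=L-\sum c_iB'_i$ is non-negative on $\cR(X')$. They are finite, since each $B_i'$ meets a free curve. As $L'\cdot C<0$, one of our rational curves $R$ has $L'\cdot R<0$. It is not free in $X'$. So it is free in a component $E$ of $B'$, with $E\cdot R=-k<0$.

\emph{Step 3.} Fix $\varepsilon>0$. By maximality there is a free curve $\sigma$ with $E\cdot\sigma>0$ and $L'\cdot\sigma\le\varepsilon E\cdot\sigma$. Take $\rho$ as in \eqref{cheap}, with $s=s(\rho)\ge4E\cdot\sigma$, avoiding the exceptional divisors. Attach to it $j$ copies of $\sigma$, where $r=jE\cdot\sigma$ lies in $[s/4,s/2]$, and smooth. The resulting curve $\sigma'$ satisfies
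$$s(\sigma')\ge s>r,\qquad E\cdot\sigma'\ge r,\qquad L'\cdot\sigma'\le\varepsilon r+\varepsilon s\le5\varepsilon r.$$
So Lemma \ref{frob} applies at $r$ of its points on $E$. We get a rational curve of class $q\sigma'$ with contact $q$ at $r$ points, each of which sweeps out $E$.

At each of these points attach a cover of degree $\lfloor q/k\rfloor$ of a deformation of $R$. Give it a section $\zeta$ with a pole of order $q$ at the node, and $q-k\lfloor q/k\rfloor$ simple zeros as legs. This is a log tree for $(X',E)$. By Lemma \ref{smooth} its class is in $\cR(X')$, so
$$0\le5\varepsilon rq+r\lfloor q/k\rfloor\,L'\cdot R.$$
Letting $q\to\infty$ and then $\varepsilon\to0$ gives $L'\cdot R\ge0$, a contradiction.
\end{proof}

\subsection{The open case}

\begin{proposition}\label{open}
Let $U$ be simply connected and contain a very free rational curve $\tau$. Let $X$ be a smooth projective compactification whose boundary is a divisor with components $Z_i$. If $\alpha$ is movable, $Z_i\cdot\alpha=0$ for all $i$, and $\mu_{\alpha,min}(T_X)>0$, then $\alpha\in\overline{\cR(U)}$.
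\end{proposition}

\begin{proof}
Only finitely many prime divisors $Z$ of $X$ have $Z\cdot\tau=0$. Fix one. The deformations of $\tau$ dominate $X\times X$ by evaluation at $0$ and $\infty$. Apply Lemma \ref{degen} to a valuation extending that of $X\times Z$. The limit of $0$ lies on a component $a$ of position $0$. The limit of $\infty$ lies on a component $b$ contained in $Z$, since the general curve misses $Z$. Put $\lambda=\varphi_Z(b)>0$.

Suppose $Z$ meets $U$. Lemma \ref{path}(b) for the path from $a$ to $b$, followed by Lemma \ref{smooth}, gives a free curve of $U$ meeting $Z$. Adding these curves to $\tau$, we obtain a family $M$ as in Lemma \ref{conn}. So the curves $\theta_i$ of Lemma \ref{once} exist.

Now let $Z=Z_i$, and apply Lemma \ref{path}(b) to the path from $b$ to $a$. The tree has no leg on the boundary. On the cover of $b$, which sweeps out $Z_i$, the section $\zeta_Z$ has an extra pole of order $\lambda$. By (F1) and Lemma \ref{attach}, we may replace it by $\lambda$ simple poles at general points. Attach deformations of $\theta_i$ at $\lambda-1$ of them, and call $\kappa_i$ the total class.

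The last pole can be attached to a general free curve of $X$ at any one of its points on $Z_i$. Smoothing removes this intersection point, creates no other on the boundary, and adds $\kappa_i$ to the class. Hence
$$\beta\in\cR(X)\ \Longrightarrow\ \beta+\textstyle\sum_i(Z_i\cdot\beta)\kappa_i\in\cR(U).$$
Let $\beta$ tend to $\alpha$, using Proposition \ref{proj}.
\end{proof}

\section{Curves with prescribed contacts}\label{stypes}

\subsection{The inductive statement}
Let $(X,B)$ be as in \S\ref{slog}. Take a finite set of \emph{labels} $\nu$, each with a component $B_\nu$ of $B$ and an integer $k_\nu\ge1$. Several labels may have the same component, and some components may have none. For each $\nu$, remove the other components and take the $k_\nu$-th root stack along $B_\nu$. Glue these stacks along $X\setminus B$. We get a smooth, possibly non-separated, Deligne--Mumford stack $\cX$ with disjoint root divisors $P_\nu$.

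Curves in $\cX$ are always assumed to meet $X\setminus B$. They are curves in $X$ whose points on $B$ are labelled, a point with label $\nu$ lying on $B_\nu$ only, with contact divisible by $k_\nu$. The usual facts on free curves hold in $\cX$.

To return to varieties we use a frame construction similar to that of \cite{CT2}. For $A$ ample on $X$, let $\widetilde U$ be the open subset of the vector bundle $\bigoplus_\nu(\cO(P_\nu)\otimes A)^{\oplus2}$ over $\cX$ where no pair vanishes. The pairs define a morphism $\widetilde U\to X\times\prod_\nu\bP^1$, and identify each $\cO(P_\nu)$ with $\cO(1)\otimes A^{-1}$. The remaining data are sections and isomorphisms of line bundles on this product, subject to algebraic conditions. So $\widetilde U$ is a smooth quasi-projective variety.

A curve in $\cX$ lifts to $\widetilde U$ if $A$ is ample enough. On the lift, $T_{\widetilde U}$ is an extension of $T_\cX$ by an ample bundle. We shall prove by induction:

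\smallskip
\noindent$(M_n)$ \emph{Let $\dim X\le n$, and let $f$ be a curve in $\cX$ with $f^*T_\cX$ ample. Then $\cX$ contains very free rational curves whose degrees on a given finite set of line bundles are, after rescaling, arbitrarily close to those of $f$.}

\begin{lemma}\label{enough}
The conclusion of $(M_n)$ holds whenever $\cX$ contains a very free rational curve.
\end{lemma}

\begin{proof}
Lift this curve and $f$ to $\widetilde U$. Then $\pi_1(\widetilde U)$ is finite. Lift an \'etale cover of $f$ to the universal cover, apply Proposition \ref{open} to its class, and project back.
\end{proof}

\subsection{Curves with general moduli}
Consider a family of curves of genus $g$ in $\cX$ which covers $X$. Call it \emph{marked} if each label $\nu$ is carried by one point $p_\nu$, which has contact $k_\nu$ and sweeps out $B_\nu$.

\begin{lemma}\label{reduce}
Let $\dim X\le n$ and $g>n^2+n$, and let a marked family dominate $M_g$. Let $\Sigma\subset X$ be a countable union of proper subvarieties. Then some member factors through a curve in a stack $\cW$ of the above kind, along which $T_\cW$ is ample. Here $\cW$ lies over a variety $W\to X$ with $\dim W\le\dim X$, whose image is not contained in $\Sigma$. The labels of $\cW$ include those of $\cX$, and general free curves of $\cW$ map to curves of $\cX$ with the same divisors $P_\nu$.
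\end{lemma}

\begin{proof}
Let $f:C\to\cX$ be a general member, $d=\dim X$, and $N=f^*T_\cX/T_C$. The tangent space of the family generically generates $N$. Let $T^+\subset f^*T_\cX$ be the maximal ample subbundle, and $Q$ the quotient, so that $\deg Q\le0$.

If $T_C\to Q$ is non-zero, the Kodaira--Spencer map factors through $H^0(Q/T_C)$. This sheaf is generically generated, so
$$h^0(Q/T_C)\le\deg(Q/T_C)+\operatorname{rk}(Q/T_C)\le2g-3+d.$$
Thus $T_C\to Q$ is zero whenever the Kodaira--Spencer rank exceeds $2g-3+n$. Then $Q$ is generically generated of degree at most $0$, hence trivial. If $Q=0$, take $\cW=\cX$.

Otherwise take a component of the subfamily through a very general point. Its Kodaira--Spencer rank is smaller by at most $d$. Its tangent vectors give sections of $N$ vanishing at a point, hence with zero image in $Q$. So it sweeps out a subvariety of dimension less than $d$.

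Take a smooth model $W$ of this subvariety on which the evaluation is toroidal and equidimensional, as in Lemma \ref{degen}, with boundary $B_W$ containing the preimage of $B$. Give each point of $C$ on $B_W$ its own label and contact order. After a base change, we have a marked family on $W$. A general point of the component swept out by $p_\nu$ maps to $B_\nu$ only. General points of the components carrying new labels map outside $B$. This gives the stated compatibility.

Now repeat. There are at most $n$ steps, and the rank stays at least $3g-3-n^2>2g-3+n$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sproof}

\subsection{The induction}
The statement $(M_0)$ is empty. Assume $(M_{n-1})$, and let $\cX$ have dimension $n$ and contain a curve with ample $T_\cX$. By Lemma \ref{enough}, we need one very free rational curve in $\cX$.

It suffices to find, for each non-constant rational map $h$ from $X$ to a projective variety, a free rational curve of $\cX$ not contracted by $h$. Indeed, let $r$ be the largest rank of the ample part of $T_\cX$ on a free rational curve, with $r=0$ if there is none. Smoothing unions of two free curves shows that these ample parts define a distribution of rank $r$, tangent to all free curves. Its leaves are algebraic, being swept out by the deformations of a curve fixing a point. If $r<n$, it defines a map $h$ contracting all free curves.

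\smallskip
\emph{Step 1: a degeneration.} Take a cover of our curve of genus $g>n^2+n$, lift it to $\widetilde U$, and apply Lemma \ref{frob}. We get a family of curves in $\cX$, with two points $c_1,c_2$, which dominates $M_{g,2}\times X\times X$. Apply Lemma \ref{degen} to a valuation extending that of $\{c_1=c_2\}\times X\times X$, with $h$ regular on $X'$ and $B'$ containing the preimage of $B$.

The general curve avoids the exceptional divisors. So any non-constant log tree whose legs are copies of the legs of the limit smooths to a free curve of $\cX$.

The limit consists of a smooth curve $a$ of genus $g$, with general moduli, and of branches attached to it. One branch $T$ contains the limits of $c_1$ and $c_2$. These map to two general points of $X$. So $T$ is not contracted by $h$, and it contains a component $b$ of position $0$.

Apply Lemma \ref{path}(b) to the path from $b$ to $a$. We get a log tree $\Theta$ containing covers of all components of $T$, with one new leg of contact $\varphi(a)$. If $\varphi(a)=0$, its smoothing is the required curve.

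\smallskip
\emph{Step 2: the curve $a$ falls into a divisor.} Otherwise $a$ lies in a single component $E$ of $B'$. Put $\lambda=\varphi_E(a)>0$. Smoothing $\Theta$ gives \emph{teeth}: rational curves with one new leg, of contact $\lambda$ along $E$, through a general point of $E$.

Let $p_\nu$ be the nodes and legs on $a$, with $p_1$ the node of $T$. At $p_\nu$ the curve $a$ has contact $m_\nu$ along $E$, and $k_\nu\ge0$ along at most one other component. Then $E\cdot a=\sum m_\nu$.

Lemma \ref{path}(a), for the path from $a$ to $b$, gives one more branch, with no new leg of non-zero contact. Index it by $\nu=0$. For some integer $w\ge1$, its contacts are
$$m_0=wm_1+\lambda,\qquad k_0=wk_1.$$
Use the $\nu$ with $k_\nu>0$ as labels on $(E,B'_E)$, and let $\cX_E$ be the resulting stack. For a rational curve $R$ in $\cX_E$, put $n_\nu=P_\nu\cdot R$ if $k_\nu>0$. If $k_\nu=0$, we are free to choose an integer $n_\nu\ge0$. We claim that there is a free or constant $R$, through a general point of $E$, with
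\begin{equation}\label{defect}
n_1>0,\qquad\delta:=E\cdot R-\sum_{\nu\ge0}n_\nu m_\nu<0.
\end{equation}

Take a cover $a'\to a$ of large degree $d$. We require it to have one point of ramification index $w$ over $p_1$, labelled $0$, and to be unramified at all other points over the $p_\nu$. Its numbers of labelled points are $n_0=1$, $n_1=d-w$, and $n_\nu=d$ otherwise. So for $a'$ we have $\delta=-\lambda$. If $a$ is constant, all $k_\nu$ vanish. We then take $R$ constant, with these numbers.

Otherwise the curves $a$ form a marked family covering $E$ and dominating $M_g$. Apply Lemma \ref{reduce}, with $\Sigma$ containing the non-free rational curves of $\cX_E$. If $k_1>0$, add to $\cW$ the label $0$, with $w$ times the order of the label $1$. Along $a'$, the tangent bundle of the enlarged stack has colength at most $w-1$ in the pullback of the ample bundle $T_\cW|_a$. It is therefore ample for large $d$.

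Since $\dim W\le n-1$, the statement $(M_{n-1})$ gives very free rational curves whose degrees on $\cO(E)$ and the $\cO(P_\nu)$ are nearly proportional to those of $a'$. Choose the remaining $n_\nu$ in nearly the same proportion, after multiplying the curve if necessary. Then \eqref{defect} holds. One of these curves through a very general point of $W$ is free in $\cX_E$. This proves the claim.

\smallskip
\emph{Step 3: reassembling.} Replace $R$ by a cover of degree $\lambda$, multiplying all the $n_\nu$ by $\lambda$, so that $\lambda$ divides $\delta$. Deform it to be general. For $k_\nu>0$ it now has $n_\nu$ points with label $\nu$, each of contact $k_\nu$ and general on its divisor. For $k_\nu=0$, choose $n_\nu$ general points of $R$ and label them $\nu$.

As $R$ is rational, \eqref{defect} gives a rational section $\zeta_E$ of $\cO(E)|_R$ with order $m_\nu$ at the points labelled $\nu$, order $-\lambda$ at $|\delta|/\lambda$ further general points, and no other zeros or poles. The component $R$ is free by (F2).

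At each point labelled $\nu$, put a copy of the corresponding branch or leg. This is possible by Lemmas \ref{degen}(2) and \ref{attach}. At the further points attach teeth. We obtain a log tree whose legs are copies of the original ones. It contains a copy of $T$, since $n_1>0$. Its smoothing is a free curve of $\cX$ not contracted by $h$. This proves $(M_n)$.

With no labels, $\cX=X\setminus B$. So the first assertion of Theorem \ref{main} is proved.

\subsection{The exact class}
Replace $f$ by a general deformation of the curve given by Lemma \ref{frob}. Only finitely many prime divisors of $U$ are disjoint from it; remove them. The new $U$ still contains a very free rational curve, so its universal cover $U_1$ is finite over it. Let $X_1\to X$ be a smooth compactification of $U_1$ whose boundary is a divisor with components $Z_i$.

Let $\alpha$ be the sum of the classes of all lifts of a suitable \'etale cover of $f$. It vanishes on the $Z_i$ and is positive on every other prime divisor. Moreover $\mu_{\alpha,min}(T_{X_1})>0$. The deformations of each lift pass through two general points. Comparing with multiplicities at a general point gives $\vol(G)\le(G\cdot\alpha)^n$ for every big divisor $G$.

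Fix $A$ ample on $X_1$, and put $\deg Z=A^{n-1}\cdot Z$. We claim that there is $c>0$ with $\alpha\cdot Z\ge c\deg Z$ for all prime $Z\ne Z_i$. Otherwise the classes $Z/\deg Z$ of some sequence of distinct prime divisors tend to a class $P\neq0$ with $P\cdot\alpha=0$. Such a limit lies in the closed movable cone of divisors \cite[III.1]{Na}. Resolving base loci and passing to the limit gives $\vol(A+tP)\ge nt\,A^{n-1}\cdot P$. This contradicts $\vol(A+tP)\le(A\cdot\alpha)^n$ for large $t$.

Let $\Phi\subset N_1(X_1)$ be the subspace orthogonal to the $Z_i$. By the claim and \cite{BDPP}, a neighbourhood of $\alpha$ in $\Phi$ consists of movable classes. On it $\mu_{\bullet,min}(T_{X_1})$ is concave, hence positive near $\alpha$. By Proposition \ref{open}, the convex cone $\cR(U_1)\subset\Phi$ is dense near $\alpha$. So it contains $\alpha$ in its interior, and a multiple of $\alpha$ is the class of a very free curve of $U_1$. Its image in $U$ has the required class.

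\subsection{The bundle $\cE$}
Take $A$ ample on $X$, and $m$ such that $\cE'=\cE^{\otimes m}\otimes A^{-1}$ is ample on $C$. Apply what we have proved to the total space of $\cE'^{\oplus r}$, where $r=\operatorname{rk}\cE'$, and to the lift of $f$ by the zero section. We get a very free rational curve through a general point, hence through a frame. On its projection to $U$, the bundle $\cE'$ is generically generated. So $\cE$ is ample there. This completes the proof of Theorem \ref{main}. \qed

\section{Orbifold pairs and singular varieties}

Let $\pi:X'\to X$ be a Kawamata cover adapted to $(X,D)$, with group $G$, and let $V=\pi^*T(X,D)$. Ampleness of $T(X,D)$ along a curve means ampleness of $V$ on its preimage. The invariant direct image $\cE_m=\pi_*^G(V^{\otimes m})$ is a vector bundle. As in \cite[\S4]{Ca},
\begin{equation}\label{incl}
\pi^*\cE_m\subset V^{\otimes m}\subset\pi^*\big(\cE_m\otimes\cO(\lceil D\rceil)\big).
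\end{equation}
So, for a curve not contained in $\Supp D$, $T(X,D)$ is ample along it if and only if $\cE_m$ is ample on it for some $m$. By the tensor product theorem, the same equivalence holds for positivity of the minimal slope on a movable class.

\begin{proof}[Proof of Theorem \ref{orb}]
The bundle $T_X$ is ample on $C$, since $V\subset\pi^*T_X$ is generically an equality along the curve. Apply Theorem \ref{main} with $\cE=\cE_m$, and take $g$ general.

For integral multiplicities, a cover of $C$ lifts to the root stack of $U$ with orders $m_i$. The tangent bundle of this stack is $T(X,D)$. Form the variety $\widetilde U$ over it as in \S\ref{stypes}, and apply Theorem \ref{main} to $\widetilde U$. A general curve so obtained is very free in the root stack and transverse to its root divisors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{src}]
If $(X,D)$ is slope rationally connected, Lemma \ref{curves} applied to $\cE_m$ gives a curve to which Theorem \ref{orb} applies. Conversely, a rational curve on which $\cE_m$ is ample is very free. Its general deformation avoids any set of codimension two, so $\cE_m$ has positive minimal slope on its class. Finally, a rational curve of the root stack through two very general points is very free.
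\end{proof}

\begin{proof}[Proof of Corollary \ref{sing}]
For (1), a general complete intersection curve of large degree lies in $Y_{reg}$. By the Mehta--Ramanathan theorem, $T_Y$ is ample on it. For (2), the vanishing is equivalent to the existence of a curve in $Y_{reg}$ with ample restricted tangent bundle \cite[Theorem 1.5]{JLR}. In both cases apply Theorem \ref{main} to $Y_{reg}$.
\end{proof}

\section{Some questions}

Theorem \ref{main} starts from an actual complete curve in $U$. For $U=X$, Lemma \ref{curves} supplies one from a numerical hypothesis. For a general $U$ we have not proved the numerical statement:

\begin{question}
Let $\alpha$ be a movable class on $X$, orthogonal to the components of $X\setminus U$, with $\mu_{\alpha,min}(T_X)>0$. Does $U$ contain a complete curve with ample restricted tangent bundle?
\end{question}

Our proof also uses generic smoothness throughout, and says nothing on the following.

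\begin{question}
Does Theorem \ref{main} hold in positive characteristic?
\end{question}

\end{document}
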